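\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\FM}{\mathbb{FM}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\tW}{{\widetilde{W}}}
\newcommand{\ttau}{{\widetilde{\tau}}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\ev}{\mathrm{ev}}
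\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[Crepant transformations of fourfolds]{Crepant transformations of fourfolds:\\ Gamma classes and Fourier-Mukai}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ and $Y$ be birational nonsingular projective varieties of dimension at most 4 which are minimal over a common base. Examples are the two sides of a flop, two crepant resolutions, and birational Calabi-Yau fourfolds. We prove Iritani's integral form of the crepant transformation conjecture for $X$ and $Y$. The genus 0 descendent theories agree after an analytic continuation and a symplectic transformation $\sU$. Through the Gamma class, $\sU$ is induced by a Fourier-Mukai transformation which is an isometry of topological $K$-theory lattices. Nothing is assumed about exceptional loci or about convergence. In dimension $n>4$, we reduce the same statement to a form of the Gamma conjecture in dimensions at most $n-2$.
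\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}
A crepant birational map $X\dashrightarrow Y$ is expected to produce two identifications. Ruan's conjecture, in the form given in \cite{CIT,CR}, asserts that the genus 0 descendent theories of $X$ and $Y$ agree after an analytic continuation and a linear symplectic transformation $\sU$. Bondal, Orlov, and Kawamata \cite{BO,Ka} predict a Fourier-Mukai equivalence. Iritani \cite{I1,I2} proposed a link between the two: if $K$-theory is mapped to Givental's space by means of the Gamma class, then $\sU$ should come from an isomorphism of $K$-groups.

Pandharipande and Tseng \cite{PT} established the proposal for the Hilbert scheme and the symmetric product of $\CC^2$. They matched the connection matrix found in \cite{OP} with Haiman's calculation of the Fourier-Mukai transformation. The proposal has also been verified for toric wall-crossings \cite{BH,CIJ}, Grassmannian flops \cite{PSW}, simple flops \cite{CT}, and surface singularities of type D \cite{BM}. In each case, the exceptional locus has a prescribed shape, and the proof rests on explicit solutions of the quantum differential equation.

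Our main result is a proof of Iritani's proposal for arbitrary nonsingular minimal models of dimension at most 4 over a base. We never solve the quantum differential equation of $X$. Instead, we follow it through a sequence of blow-ups and blow-downs and show that every Stokes phenomenon met along the way is given by algebraic kernels.

\subsection{Descendents}\label{ss:desc}
Fix a complex projective variety $B$ and an ample class $A$ on $B$. A {\em $B$-variety} is a connected nonsingular projective variety $W$ with a morphism $W\to B$. It is {\em minimal} if $K_W$ has nonnegative degree on every curve contracted by the morphism. We will compare minimal $B$-varieties $X$ and $Y$ which are birational over $B$. There are two basic cases:
\begin{enumerate}
\item[$\bullet$] $X$ and $Y$ are crepant resolutions of $B$, for example the two sides of a flop.
\item[$\bullet$] $B$ is a point, and $X$ and $Y$ are birational varieties with nef canonical class, for example Calabi-Yau varieties.
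\end{enumerate}

Let $H(W)=H^*(W,\CC)$, with Poincar\'e pairing $(\,,\,)$. We decompose an even class by degree as $\tau=\tau_0+\tau_2+\tau_{\geq4}$. The genus 0 descendent invariants define an operator $\sM$ on $H(W)$,
\begin{equation}\label{eq:M}
\big(\sM(\tau,w,z)a,b\big)=(a,b)+\sum_{\beta,\,l}\frac{w^{A\cdot\beta}}{l!}\Big\langle a,\underbrace{\tau,\dots,\tau}_{l},\frac{b}{z-\psi}\Big\rangle_{0,\beta}^W\,.
\end{equation}
The variable $w$ records the curves which are not contracted. As usual, $\tau_2$ is exponentiated by the divisor equation. We will see that \eqref{eq:M} converges for $|w|<1$, $z\neq0$, and $\tau$ in a connected neighborhood $\cU_W\subset H^{\mathrm{ev}}(W)$ of the large radius limit.

Let $X$ be minimal, let $k\geq1$, and let $\Lambda=\CC[w]/(w^k)$. Consider the manifold of classes $\tau\in H^{\mathrm{ev}}(X)\otimes\Lambda$ whose value at $w=0$ lies in $\cU_X$ and has $\tau_0=0$. For such $\tau$, the operator $\sM$ is a polynomial in $1/z$, and we obtain a lattice
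$$\sT^X(\tau)=\sM(\tau,w,z)\cdot H(X)\otimes\Lambda[[z]]\ \subset\ H(X)\otimes\Lambda((z))\,.$$
Up to the sign of $z$, completion, and a scalar factor $e^{\tau_0/z}$, these lattices are the tangent spaces of Givental's Lagrangian cone modulo $w^k$. The cone is swept out by the subspaces $z\sT^X(\tau)$, see \cite{Gi}. The map $\sT^X$ is a holomorphic immersion into the Grassmannian of $\CC[[z]]$-lattices. Two immersions are {\em related by analytic continuation} if there is an immersion of a connected complex manifold which coincides with each of them on a nonempty open set.

\subsection{Fourier-Mukai}
Let $K(W)\subset H(W)$ be the image of topological $K$-theory, even and odd, under the Chern character. It is $K$-theory modulo torsion. The Euler form is
$$\chi(a,b)=\int_W\big(e^{\pi\ii\deg/2}a\big)\cdot b\cdot\mathrm{td}_W\,.$$
Let $n=\dim W$ and $\mu=\frac12(\deg-n)$. Let $\Gamma_W$ be the product of $\Gamma(1+\delta)$ over the Chern roots $\delta$ of $T_W$. Iritani's map is
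$$\Psi^W(a)=(2\pi)^{-n/2}\,z^{-\mu}z^{c_1(W)}\Big(\Gamma_W\cdot(2\pi\ii)^{\deg/2}a\Big)\,.$$
It takes values in $\widetilde{\mathcal H}^W=H(W)[z^{\pm1/2},\log z]$.

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be minimal $B$-varieties of dimension at most $4$ which are birational over $B$. There exist a kernel in $D^b(X\times Y)$, supported on $X\times_BY$, and a symplectic transformation
$$\sU\in\mathrm{Hom}\big(H(X),H(Y)\big)[z,z^{-1}]$$
with the following properties.
\begin{enumerate}
\item[(i)] The Fourier-Mukai transformation $\FM:K(X)\to K(Y)$ of the kernel is an isomorphism which preserves Euler forms. Its inverse is also a Fourier-Mukai transformation.
\item[(ii)] For every $k$, the immersions $\sU\,\sT^X$ and $\sT^Y$ are related by analytic continuation.
\item[(iii)] The diagram below commutes.
$$\xymatrix{K(X)\ar[r]^{\FM}\ar[d]_{\Psi^X}&K(Y)\ar[d]^{\Psi^Y}\\ \widetilde{\mathcal H}^X\ar[r]^{\sU}&\widetilde{\mathcal H}^Y}$$
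\end{enumerate}
\end{thm}

Here, {\em symplectic} means that the pairing $(a(-z),b(z))$ is preserved. Part (ii) is Ruan's conjecture for the big descendent theory with all curve classes. Parts (i) and (iii) are Iritani's refinement. Since $\FM$ is algebraic, it preserves the subspaces $\bigoplus_{p-q=j}H^{p,q}$ and is linear over the cohomology of $B$.

Invariance of quantum cohomology was proven for threefold flops by Li and Ruan \cite{LR}, and for simple flops by Lee, Lin, and Wang \cite{LLW}. McLean \cite{M1} compared the small quantum products of birational Calabi-Yau varieties. In dimension 4, one cannot proceed one flop at a time within nonsingular varieties: Fujino and Sato \cite{FS} have found nonsingular minimal fourfolds which are not connected by nonsingular elementary flops.

\subsection{Stokes structures}
The quantum differential equation of a $B$-variety $W$ splits formally at $z=0$ into blocks, one for each eigenvalue of quantum multiplication by the Euler field. In a sector, the splitting lifts to actual solutions, and hence by $\Psi^W$ to a decomposition of $H(W)$. In Definition \ref{def:gamma}, we formulate a {\em condition $(\Gamma)$} whose main requirement is that the projectors of this decomposition be Fourier-Mukai transformations. It is a $K$-theoretic version, relative to $B$, of conjectures of Katzarkov-Kontsevich-Pantev \cite{KKP}, Galkin-Golyshev-Iritani \cite{GGI}, and Sanda-Shamoto \cite{SS}.

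\begin{thm}\label{thm:any}
Let $X$ and $Y$ be minimal $B$-varieties of any dimension $n$. Suppose they are connected by blow-ups and blow-downs of $B$-varieties along nonsingular centers which satisfy $(\Gamma)$. Then the conclusions of Theorem \ref{thm:main} hold.
\end{thm}

\begin{thm}\label{thm:gamma}
Condition $(\Gamma)$ holds for all minimal $B$-varieties and for all $B$-varieties of dimension at most $2$. In dimension at most $4$, it is invariant under birational equivalence over $B$.
\end{thm}

Theorem \ref{thm:main} follows from these two results and weak factorization. To speak of Stokes structures at all, we need the quantum product of an arbitrary projective variety to converge. We prove the following estimate for this purpose.

\begin{thm}\label{thm:bound}
Let $W$ be a nonsingular projective variety with a very ample class $h$ and a norm on $H(W)$. There is a constant $C$ such that, for all $d>0$ and $l\geq0$,
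$$\sum_{h\cdot\beta=d}\big|\langle\gamma_1,\dots,\gamma_l\rangle^W_{0,\beta}\big|\ \leq\ l!\,C^{\,l+d}\prod_i\|\gamma_i\|\,.$$
\end{thm}

Bounds of this shape were conjectured by Zinger, who proved them for projective complete intersections \cite{Z}. Iritani \cite{I6} has proven convergence in the presence of a suitable torus action. For general $W$, McLean \cite{M2} obtained bounds which are factorial in $d$. Like McLean, we start from Siebert's formula for the virtual class.

The rest of the argument relies on Iritani's formal decomposition theorem for blow-ups \cite{I4}. The idea of following a block through a weak factorization is due to Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY}, see also \cite{Gu} for integral questions on fourfolds. The analytic form of the decomposition and its relation to Orlov's decomposition were predicted in \cite[Remark 1.5]{I4}. They were established for toric blow-ups in \cite{I3}, from which we borrow the idea of gluing by a Riemann-Hilbert problem. Blow-ups of points were studied in \cite{MX}. The asymptotic calculation of Section \ref{ss:origin} is essentially that of Shen and Shoemaker \cite{ShSh}, supplemented by a comparison of leading terms with Iritani's isomorphism.

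Our results have three limitations. We do not prove that the kernel of Theorem \ref{thm:main} defines an equivalence of categories. We treat only genus 0 and do not allow orbifolds, so the theorem of \cite{PT} is not a special case. In dimension 5, the missing input is condition $(\Gamma)$ for threefolds.

\section{Convergence}\label{sec:conv}

\subsection{Projective space}
Embed $W$ as a proper subvariety of $\PP=\PP^s$ with hyperplane class $h$. Choose $r$ forms of a common degree $b$ which generate the ideal sheaf of $W$, and let $V_0=\cO(b)^{\oplus r}$. On $W$, we have an exact sequence
$$0\to N\to V_0\to N'\to0\,,$$
where $N$ is the normal bundle. All three bundles are globally generated. For such a bundle $V$, let $E(V)=\pi_*f^*V$ be the associated bundle on the space of genus 0 stable maps. Let $E=E(V_0)$ and $h_i=\ev_i^*h$. The letter $C$ denotes various constants which are independent of $l$ and $d$.

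\begin{lem}\label{lem:proj}
For $d>0$ and all exponents $a_i\geq0$, we have
$$\Big|\int_{\Mbar_{0,l}(\PP,d)}c(E^\vee)\prod_i h_i^{a_i}\Big|\leq l!\,C^{\,l+d}\,.$$
\end{lem}

\begin{proof}
We localize with torus weights $\lambda_0,\dots,\lambda_s$ specialized to distinct complex numbers of modulus 1. Replace $c(E^\vee)$ by $\sum_j x^jc_j(E^\vee)$. The equivariant integral is a polynomial in $x$, and the required integral is one of its coefficients. By Cauchy's estimate, it suffices to bound the polynomial for $|x|=1$.

Kontsevich's formula \cite{Ko} is a sum over decorated trees, weighted by $1/|\mathrm{Aut}|$. An edge of degree $a$ joining the fixed points $i$ and $j$ contributes
$$\pm\frac{a^{2a-1}}{(a!)^2(\lambda_i-\lambda_j)^{2a}}\prod_{k\neq i,j}\ \prod_{c=0}^a\Big(\frac ca\lambda_i+\frac{a-c}a\lambda_j-\lambda_k\Big)^{-1}.$$
The modulus is at most $C^a$, since $\lambda_k$ does not lie on the chord from $\lambda_i$ to $\lambda_j$. A vertex $v$ over $i$, of valence $m_v$ and with $l_v$ markings, contributes
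$$e(T_i\PP)^{m_v-1}\Big(\prod\omega^{-1}\Big)\Big(\sum\omega^{-1}\Big)^{m_v+l_v-3},$$
where $\omega=(\lambda_i-\lambda_j)/a$ runs over the adjacent edges. Let $d_v$ be the total degree of these edges. Since $\lambda_i/(\lambda_i-\lambda_j)$ has real part $\frac12$, we have $\frac12\leq|\sum\omega^{-1}|\leq Cd_v$. So the vertex factor is at most $C^{d_v}m_v!\,(Cd_v)^{l_v}$. The bundle $E$ has rank $r(bd+1)$ and weights of modulus at most $b$, so the integrand contributes at most $C^d$.

The sum over the positions of the markings gives $(Cd)^l\leq l!\,C^le^d$. A tree can be decorated by degrees and fixed points in at most $C^d$ ways, and $\prod m_v\leq4^d$. Finally, the sum of $\prod(m_v-1)!/|\mathrm{Aut}|$ over trees with at most $d$ edges is bounded by the number of plane trees, which is at most $C^d$.
\end{proof}

\subsection{Auxiliary markings}
Let $M=\Mbar_{0,l}(\PP,d)$. The substack $M_W\subset M$ of maps to $W$ is the zero scheme of a section of $E$. By Siebert's formula \cite{Si}, its virtual class is the part of the expected dimension of
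\begin{equation}\label{eq:siebert}
c(E(N))\cap s(M_W,M)\,.
\end{equation}
The bundles $E(V)$ are not positive. We will express them through globally generated bundles by adding markings.

Let $D\subset\PP$ be a very general hypersurface of degree $k=2s+rb+1$. Then $D$ contains no rational curve \cite{Cl}. By \cite{PR}, the normalization of a rational curve of degree $d'$ meets $D$ in at least $(k-2s)d'+2$ distinct points. By the Riemann-Hurwitz formula, the same holds for multiple covers. Therefore,
\begin{equation}\label{eq:hyp}
\#f^{-1}(D)>rb\deg f\quad\text{for every nonconstant }f:\PP^1\to\PP\,.
\end{equation}
Let $m=kd$. Let $M'\subset\Mbar_{0,l+m}(\PP,d)$ be the closure of the locus of maps with nonsingular domain for which $f^*D$ is the sum of the last $m$ markings $x_1,\dots,x_m$. The forgetful map $\rho:M'\to M$ has degree $m!$, and every component of $M'$ dominates $M$.

\begin{lem}\label{lem:marks}
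Let $V$ be $V_0$, $N$, or $N'$. Evaluation at $x_1,\dots,x_m$ embeds $E(V)$ as a subbundle of $J(V)=\bigoplus_i\ev_{x_i}^*V$. This holds over $M'$ for $V_0$, and over $M'_W=\rho^{-1}(M_W)$ for $N$ and $N'$.
\end{lem}

\begin{proof}
Let $f$ be a point of $M'$. Every component of the domain which maps into $D$ is contracted. We claim that every connected component $T$ of $f^{-1}(D)$ contains some $x_i$. Choose a one-parameter smoothing of $f$ in the locus which defines $M'$. On the total space, $f^*D=\sum x_i+F$, with $F$ effective and supported in the special fiber. If $T$ contains no $x_i$, then $T$ is the support of a connected component $F_T$ of $F$. Hence $F_T^2=F_T\cdot f^*D=0$. This contradicts Zariski's lemma, since $T$ is not the whole fiber.

A section of $f^*V$ which vanishes at all the $x_i$ therefore vanishes on $f^{-1}(D)$. On a component of degree $d'>0$, the bundle $f^*V$ is a sum of line bundles of degrees between $0$ and $rbd'$. By \eqref{eq:hyp}, the section vanishes on that component. It then vanishes on the contracted components as well.
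\end{proof}

\subsection{Proof of Theorem \ref{thm:bound}}
Let $Q(V)=J(V)/E(V)$, and write $J$ and $Q$ when $V=V_0$. The bundles $J(V)$ and $Q(V)$ are globally generated. For a globally generated bundle $G$, the classes $c(G)$ and $s(G)=c(G^\vee)^{-1}$ take effective classes to effective classes. Write $\alpha\leq\alpha'$ if $\alpha'-\alpha$ is effective. Since $J(-)$ and $Q(-)$ are exact, we have
$$c(J(N))\cap\alpha\leq c(J)\cap\alpha\,,\qquad s(Q(N))\cap\alpha\leq s(Q)\cap\alpha$$
for every effective class $\alpha$ on $M'_W$.

By Lemma \ref{lem:marks}, $M'_W$ is the zero scheme of a section of $J$. On the blow-up of $M'$ along $M'_W$, the line bundle $\cO(F)$ of the exceptional divisor is a subbundle of $J$ with globally generated quotient $R$. Let $\sigma$ be the push-forward of $c(R)\cap[F]$ to $M'_W$. Then $\sigma$ is effective, and
$$s(M'_W,M')=c(J)^{-1}\cap\sigma\,.$$
Since $c(R)\cdot F=c(J)-c(R)$, we have $\sigma\leq c(J)\cap[M']$ on $M'$. By \cite[Proposition 4.2]{Fu}, $m!$ times the class \eqref{eq:siebert} equals
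$$\rho_*\Big(c(J(N))\,c(Q(N))^{-1}c(J)^{-1}\cap\sigma\Big)\,.$$
The class inside the parentheses is a signed sum of effective classes. On $M'$, their unsigned sum is at most
$$c(J)^2\,s(J)\,s(Q)\cap[M']=c(J)^2\,s(J)^2\,c(E^\vee)\cap[M']\,.$$

Represent the $\gamma_i$ by harmonic forms. By Wirtinger's theorem, the integral of $\gamma_1\otimes\dots\otimes\gamma_l$ over an effective cycle in $W^l$ is bounded by $C^l\prod\|\gamma_i\|$ times the integral of $e^{h_1+\dots+h_l}$. So the left side of Theorem \ref{thm:bound} is at most $C^l\prod\|\gamma_i\|$ times
\begin{equation}\label{eq:major}
\frac1{m!}\int_{M'}e^{h_1+\dots+h_l}\,c(E^\vee)\prod_{i=1}^m\ev_{x_i}^*\,g(h)\,,\qquad g(h)=\Big(\frac{1+bh}{1-bh}\Big)^{2r}.
\end{equation}

On the universal curve over $M'$, the divisor $f^*D-\sum x_i$ is swept out by contracted components. Hence, for $a\geq1$, the classes $\sum_i\ev_{x_i}^*h^a$ and $k\,\pi_*f^*h^{a+1}$ have the same cap product with $[M']$. We may therefore replace the last product in \eqref{eq:major} by $e^\kappa$, where $\kappa=\pi_*f^*P(h)$ and $P(h)=kh\log g(h)$. The integrand is now pulled back from $M$, and \eqref{eq:major} becomes
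$$\sum_{j=0}^{\dim M}\frac1{j!}\int_{\Mbar_{0,l+j}(\PP,d)}e^{h_1+\dots+h_l}\,c(E^\vee)\prod_{i=l+1}^{l+j}P(h_i)\,.$$
By Lemma \ref{lem:proj}, the $j$-th term is at most $\frac{(l+j)!}{j!}C^{\,l+j+d}$. Since $(l+j)!\leq2^{l+j}\,l!\,j!$ and $\dim M\leq C(l+d)$, the Theorem follows. \qed

\subsection{The domain of convergence}
The quantum product of a $B$-variety $W$ is defined by
$$(a\star b,c)=\int_Wabc+\sum_{\beta\neq0,\,l}\frac{w^{A\cdot\beta}e^{\tau_2\cdot\beta}}{l!}\langle a,b,c,\underbrace{\tau_{\geq4},\dots,\tau_{\geq4}}_l\rangle_{0,\beta}\,.$$
By the dimension constraint, only terms with $l\leq C\,h\cdot\beta$ occur. Fix a large constant $c_0$, and let $\cU_W$ be the set of $\tau$ for which
$$-\mathrm{Re}\,\tau_2-c_0\log\big(2+\|\tau_{\geq4}\|\big)\,h$$
is positive on the closed cone of curves minus the origin. By Theorem \ref{thm:bound}, the series converges absolutely and locally uniformly on $\cU_W\times\{|w|<1\}$.

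The open set $\cU_W$ is preserved by translation by $-th$ for $t\geq0$, and every compact set is moved into $\cU_W$ for $t$ large. So $\cU_W$ is connected. The operator $y^{-h/z}\sM(\tau+h\log y,w,z)$ is a power series in $y$ which solves a differential equation with a regular singularity at $y=0$ and nilpotent residue. Hence $\sM$ is also holomorphic on $\cU_W\times\{|w|<1\}$, for $z\in\CC^*\cup\{\infty\}$.

\section{Quantum differential equations}\label{sec:qde}

\subsection{The differential equation}
Let $W$ be a $B$-variety of dimension $n$ with Euler field $\mathsf{E}=c_1(W)+(1-\frac12\deg)\tau$. The quantum connection is
$$\nabla_v=\partial_v+\frac1z\,v\star\,,\qquad\nabla_{w\partial_w}=w\partial_w+\frac1z\,A\star\,,\qquad\nabla_{z\partial_z}=z\partial_z-\frac1z\,\mathsf{E}\star+\,\mu\,.$$
The operator $\sM$ preserves the pairing $(a(-z),b(z))$ and carries these three operators to
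$$\partial_v\,,\qquad w\partial_w+\frac Az\,,\qquad z\partial_z-\frac{c_1(W)}z+\mu\,.$$
At $w=0$, the flat sections are therefore $s_W(a)=\sM^{-1}\Psi^W(a)$ for $a\in H(W)$. We use $s_W$ to identify flat sections with classes. By \cite{I1},
\begin{equation}\label{eq:euler}
\big(s_W(a)(e^{-\pi\ii}z),\,s_W(b)(z)\big)=\chi(a,b)\,.
\end{equation}

\subsection{Blocks}
Let $\cU'_W\subset\cU_W$ be the locus where $\mathsf{E}\star$ has the maximal number of distinct eigenvalues at $w=0$. Its complement is a proper analytic subset. Near a point of $\cU'_W\times\{0\}$, the generalized eigenspaces lift to a unique decomposition
$$H(W)\otimes\cO[[z]]=\bigoplus_u\cB_u$$
which is preserved by $\nabla$, see \cite[Section II.5]{Sab} or \cite{HYZZ}. Here $\cO$ is the sheaf of holomorphic functions, and $u=u(\tau)$ runs over the eigenvalues at $w=0$. The summands are orthogonal. We call them {\em blocks}. In the rest of Section \ref{sec:qde}, we set $w=0$.

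A point of $\cU'_W$ is {\em tame} if, near that point, every $\cB_u[z^{-1}]$ has a basis in which
\begin{equation}\label{eq:tame}
\nabla=d+d\Big(\frac uz\Big)+R_u\frac{dz}z
\end{equation}
with a constant matrix $R_u$. The formal flat sections $e^{-u/z}z^{-R_u}c$ then form a vector space $\Sol_u$. These spaces are locally constant on the tame locus.

The {\em dimension} of the block is the least real number $\delta$ with the following property: near the given point, every element of $e^{u/z}\Sol_u$ is a sum of terms $z^\alpha(\log z)^jb$ with $b\in\cB_u$ and $\mathrm{Re}\,\alpha\geq-\delta/2$. By the identity theorem, the dimension is unchanged when a block is continued along a path of tame points.

\begin{lem}\label{lem:tame}
Suppose $\theta_u=\nabla_{z\partial_z}+u/z$ is regular singular on $\cB_u$ for all $u$ and all $\tau$ in a nonempty open subset of $\cU'_W$. Then the tame locus is open, dense, and connected.
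\end{lem}

\begin{proof}
Let $m=\dim H(W)$. By the criterion of G\'erard and Levelt \cite{GL}, regularity means that $\theta_u^j\cB_u\subset z^{-m}\cB_u$ for all $j$. These are analytic conditions on $\tau$, so they hold on all of $\cU'_W$. Outside a proper analytic subset, $\sum_j\theta_u^j\cB_u$ is a locally free lattice preserved by $\theta_u$. Outside a further locally finite union of proper analytic subsets, shearing makes the residue nonresonant. There is then a basis in which $\theta_u=z\partial_z+R(\tau)$. By flatness, the connection matrices of $\nabla-du/z$ in the $\tau$-directions are independent of $z$. After trivializing them, we obtain \eqref{eq:tame}. Removing these analytic subsets leaves a connected dense open set.
\end{proof}

\begin{lem}\label{lem:minimal}
Let $X$ be minimal of dimension $n$. Then $e^{-\tau_0/z}\sM$ and its inverse are polynomials in $1/z$. Every point of $\cU_X$ is tame, and there is a single block, with $u=\tau_0$. Its dimension is $n$.
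\end{lem}

\begin{proof}
All curve classes which contribute at $w=0$ satisfy $c_1(X)\cdot\beta\leq0$. By the dimension constraint, $(\mathsf{E}-\tau_0)\star$ raises degree, and the $z^{-j}$ coefficient of $e^{-\tau_0/z}\sM$ raises degree by at least $2j$. So $e^{\tau_0/z}s_X(a)$ is $z^{-\mu}$ applied to a polynomial in $z$ and $\log z$. Hence the point is tame and the dimension is at most $n$. For the point class $a$, the section $e^{\tau_0/z}s_X(a)$ is a nonzero multiple of $z^{-n/2}a$.
\end{proof}

\subsection{Solutions in sectors}\label{ss:sectors}
Fix a tame point. A phase $\phi\in\RR$ is {\em generic} if no difference of distinct eigenvalues lies in $\RR e^{\ii\phi}$. We use three classical facts, see \cite{BJL}, \cite[Sections II.5 and II.6]{Sab}, and \cite{SS}.
\begin{enumerate}
\item[(S1)] For generic $\phi$, each element of $\Sol_u$ is the asymptotic expansion of a unique flat section in a sector $|\arg z-\phi|<\frac\pi2+\epsilon$. We obtain injections
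$$\sigma_u^\phi:\Sol_u\to H(W)\,,$$
locally constant in $(\tau,\phi)$, whose images $V_u^\phi$ give a direct sum decomposition of $H(W)$.
\item[(S2)] When $\phi$ crosses a value $\phi_0$, the map $\sigma_u^\phi$ changes by a map into the sum $R$ of the spaces $V_{u'}^\phi$ with $u'\in u+\RR_{>0}e^{\ii\phi_0}$. The subspace $R$ is the same on both sides of $\phi_0$.
\item[(S3)] If $\mathrm{Im}(e^{-\ii\phi}u)<\mathrm{Im}(e^{-\ii\phi}u')$, then $\chi(V_u^\phi,V_{u'}^\phi)=0$.
\end{enumerate}
Property (S3) is obtained by letting $z\to0$ in \eqref{eq:euler} along the ray $\arg z=\phi+\frac\pi2$.

\subsection{Mutations}
Let $W$ and $W'$ be $B$-varieties. A linear map $H(W)\to H(W')$ is {\em algebraic} if it is the Fourier-Mukai transformation of a complex on $W\times W'$ supported on $W\times_BW'$. Algebraic maps take $K(W)$ to $K(W')$. They are closed under sums, differences, compositions, and left and right adjoints for $\chi$, see \cite[Chapter 5]{Hu}.

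For a subspace $V\subset H(W)$, let
$$V^\perp=\{x\mid\chi(V,x)=0\}\,,\qquad{}^\perp V=\{x\mid\chi(x,V)=0\}\,.$$
We call $V$ {\em admissible} if $\chi$ is nondegenerate on $V$ and the projector $p_V$ onto $V$ along $V^\perp$ is algebraic. The projector $p'_V$ onto $V$ along ${}^\perp V$ is the left adjoint of $p_V$, so it is equivalent to require that $p'_V$ be algebraic.

\begin{lem}\label{lem:adm}
Let $V$ and $V'$ be admissible.
\begin{enumerate}
\item[(i)] $V^\perp$ and ${}^\perp V$ are admissible.
\item[(ii)] If $\chi(V',V)=0$, then $V+V'$ is admissible.
\item[(iii)] If $V\subset V'$, then $V'\cap V^\perp$ and $V'\cap{}^\perp V$ are admissible.
\end{enumerate}
Moreover, the summands of a semiorthogonal decomposition of $H(W)$ are all admissible if and only if its projectors are all algebraic.
\end{lem}

\begin{proof}
We have $p'_{V^\perp}=1-p_V$ and $p_{{}^\perp V}=1-p'_V$, which gives (i). In (ii), we have $1-p_{V+V'}=(1-p_V)(1-p_{V'})$. For (iii), use $V'\cap V^\perp=({}^\perp V'+V)^\perp$ and the symmetric formula.

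For the last claim, order the summands so that $\chi(V_j,V_i)=0$ for $j>i$, and let $F_i=\sum_{j\geq i}V_j$. The projector onto $V_i$ is $p_{F_i}-p_{F_{i+1}}$, and $V_i=F_i\cap F_{i+1}^\perp$. Now apply (ii) and (iii).
\end{proof}

Let $X$ be a $B$-variety. A linear map $\nu:H(X)\to\Sol_u$ is {\em split} at $\phi$ if $\sigma_u^\phi\circ\nu$ is algebraic and has an algebraic left inverse.

\begin{lem}\label{lem:mutation}
In the situation of {\em (S2)}, suppose that $R$ is admissible and that $V_u^\phi$ is admissible on one side of $\phi_0$. Then $V_u^\phi$ is admissible on the other side. A map into $\Sol_u$ is split on one side if and only if it is split on the other.
\end{lem}

\begin{proof}
By (S3), we can label the sides so that $V_u^+\subset R^\perp$ and $V_u^-\subset{}^\perp R$. By (S2), $V_u^++R=V_u^-+R$. This subspace is admissible by Lemma \ref{lem:adm}(ii), and then both $V_u^\pm$ are admissible by (iii). The second claim follows from
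$$\sigma_u^+=(1-p_R)\,\sigma_u^-\,,\qquad\sigma_u^-=(1-p'_R)\,\sigma_u^+\,.\qedhere$$
\end{proof}

\begin{defn}\label{def:gamma}
A $B$-variety $W$ satisfies {\em condition $(\Gamma)$} if there are a tame point and a generic phase $\phi$ at which every block has dimension at most $\dim W$ and every $V_u^\phi$ is admissible.
\end{defn}

By Lemma \ref{lem:minimal}, minimal $B$-varieties satisfy $(\Gamma)$.

\begin{prop}\label{prop:transport}
If $W$ satisfies $(\Gamma)$, then the requirements of Definition \ref{def:gamma} hold at all tame points and all generic phases. Whether a map into $\Sol_u$ is split is independent of $\phi$ and is unchanged by continuation along paths of tame points.
\end{prop}

\begin{proof}
The tame locus is connected by Lemma \ref{lem:tame}. By (S1), nothing changes while $(\tau,\phi)$ moves with $\phi$ generic. It remains to cross a value $\phi_0$ at fixed $\tau$. The subspace $R$ of (S2) is a semiorthogonal sum of admissible subspaces, so Lemma \ref{lem:mutation} applies.
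\end{proof}

\section{Blow-ups}\label{sec:blowup}

\subsection{The formal decomposition}
Let $g:\tW\to W$ be the blow-up of a $B$-variety along a connected nonsingular subvariety $Z$ of codimension $r\geq2$. Let $\jmath:D\to\tW$ be the exceptional divisor, with projection $\pi:D\to Z$, and let $p=-[D]$. Denote by $\delta_1,\dots,\delta_r$ the Chern roots of the normal bundle $N$ of $Z$, and let $\rho=c_1(N)$. Let $h$ be an ample class on $W$. We omit pull-backs of $h$ from the notation.

Let $\widetilde\nabla$ be the quantum connection of $\tW$ at the parameter $\ttau+h\log y+p\log q$. On
$$H'=H(W)\oplus H(Z)^{\oplus(r-1)}\,,$$
let $\nabla'$ be the direct sum of the quantum connections at the parameters $\tau+h\log y$ and $\varsigma_k+h\log y$ for $0\leq k\leq r-2$. Write $t=(\tau,\varsigma_0,\dots,\varsigma_{r-2})$. Let $\widetilde\sM$ and $\sM'$ be the corresponding operators \eqref{eq:M}, multiplied on the left by $y^{-h/z}$. They are power series in $y$. The superscript $\circ$ denotes restriction to the {\em origin} $y=w=\ttau=0$. For $k\in\mathbb Z$, define $\xi_k$ and its logarithm by
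$$\log\xi_k=\frac{\log q-(2k+1)\pi\ii}{r-1}\,.$$

\begin{thm}[Iritani {\cite[Theorem 5.18]{I4}}, see also \cite{I5}]\label{thm:iritani}
There are an invertible formal change of variables $t=t(y,w,\ttau)$ and an isomorphism $\sI=(\sI_W,\sI_0,\dots,\sI_{r-2})$ from $\widetilde\nabla$ to $t^*\nabla'$. The isomorphism is a formal power series in $y,w,\ttau,z$ whose coefficients are Laurent polynomials in $q^{1/(2r-2)}$. It preserves pairings and is also flat in the direction $q$. At the origin, $t^\circ$ and $\sI^\circ$ are homogeneous for $\deg z=2$ and $\deg q=2r-2$, the map $\sI^\circ$ is linear over $H^2(W)$, and
\begin{align*}
\tau^\circ&=O(q^{-1})\,,&\varsigma_k^\circ&=(r-1)\xi_k-\rho\log\xi_k+O(\xi_k^{-1})\,,\\
\sI^\circ_W(g^*\alpha)&=\alpha+O(q^{-1})\,,&\sI_k^\circ(\jmath_*\pi^*\gamma)&=\frac{\ii\,\xi_k^{1-r/2}}{\sqrt{r-1}}\big(\gamma+O(\xi_k^{-1})\big)\,.
\end{align*}
\end{thm}

To obtain this form from \cite{I4}, substitute $Q^\beta=y^{h\cdot\beta}w^{A\cdot\beta}$ for the Novikov variables of $W$. Then absorb the factor $q^{-\rho\cdot\beta/(r-1)}$ of the Novikov variables of $Z$ into $\varsigma_k$ by the divisor equation. Iritani's $\lambda_k$ is $-\xi_k$. The term $\rho\log\xi_k$ is the only one in which $\log q$ appears.

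By \cite[Remark 1.5]{I4}, we may specialize $q$ to a positive number. Since $p$ is relatively ample, we can fix $q$ so small that $\ttau+h\log y+p\log q$ lies in $\cU_\tW$ for all small $\ttau$ and all small $y\neq0$. By Section \ref{sec:conv}, $\widetilde\sM$ and $\sM'$ are then holomorphic near the origin.

\subsection{Calculation at the origin}\label{ss:origin}
At the origin, $\nabla'$ has the flat sections
$$s_W^\circ(a)=e^{-\tau^\circ/z}\Psi^W(a)\,,\qquad s_k^\circ(b)=e^{-\varsigma_k^\circ/z}\Psi^Z(b)\,.$$
The eigenvalues are $0$ and the $r-1$ numbers $(r-1)\xi_k$. Through $\sI^\circ$, the summands of $H'$ are identified with the spaces of formal flat sections of $\widetilde\nabla^\circ$. The actual flat sections are $\widetilde s^{\,\circ}=(\widetilde\sM^\circ)^{-1}\Psi^\tW$. So (S1)--(S3) and Lemma \ref{lem:mutation} apply to $\widetilde\nabla^\circ$.

Let $O_k:H(Z)\to H(\tW)$ be induced by the functor $\jmath_*(\pi^*(-)\otimes\cO_D(k))$. By Orlov's theorem \cite{Or}, $g^*$ and all the $O_k$ come from fully faithful functors with adjoints. They are thus algebraic, with algebraic left inverses and admissible images.

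\begin{prop}\label{prop:MB}
Let $k=k_0+m(r-1)$ with $0\leq k_0\leq r-2$. As $z\to0$, we have asymptotic expansions
\begin{align*}
\widetilde s^{\,\circ}(g^*a)&\sim(\sI^\circ)^{-1}s_W^\circ(a)&&\text{for }\ |\arg z|<\tfrac\pi2+\tfrac\pi{r-1}\,,\\
\widetilde s^{\,\circ}(O_kb)&\sim\pm(\sI^\circ)^{-1}s_{k_0}^\circ(e^{-m\rho}b)&&\text{for }\ |\arg z-\arg\xi_k|<\pi\,.
\end{align*}
\end{prop}

\begin{proof}
By homogeneity, all these sections are obtained from their values at $z=1$ by substituting $qz^{1-r}$ for $q$ and applying $z^{-\mu}z^{c_1(W)}$. We therefore set $z=1$ and let $q\to\infty$ in the corresponding sectors.

A power series $G(p)$ with coefficients in $H(Z)$ and constant term 1 will stand for the class $1+\jmath_*\big((G(p)-1)/(-p)\big)$. The blow-up formula for characteristic classes \cite[Section 15.4]{Fu} reads
$$\Gamma_\tW=g^*\Gamma_W\cdot\Gamma(1-p)\prod_i\frac{\Gamma(1+p+\delta_i)}{\Gamma(1+\delta_i)}\,.$$
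Only curves in the fibers of $\pi$ contribute at the origin. Their invariants are those of $\cO(-1)\to\PP^{r-1}$ with equivariant parameters $\delta_i$, and are linear over $H(Z)$. By the mirror theorem for concave bundles, see \cite{ShSh},
$$\widetilde\sM^\circ(g^*\alpha)=g^*\alpha\cdot q^{p/z}\sum_{d\geq0}q^d\,\frac{\prod_{c=0}^{d-1}(-p-cz)}{\prod_{c=1}^d\prod_i(p+\delta_i+cz)}\,.$$
For $0\leq l\leq r-2$, the value of $\widetilde\sM^\circ$ on $\jmath_*(p^l\pi^*\gamma)$ is obtained by applying $-(zq\partial_q)^{l+1}$ and replacing $\alpha|_Z$ by $\gamma$. Let
$$F(s)=q^{-s}\,\Gamma(-s)\prod_i\Gamma(s+\delta_i)\,.$$
The functional equation of the Gamma function gives
$$\Gamma_\tW\cdot\widetilde\sM^\circ(1)\big|_{z=-1}=g^*\Gamma_W\cdot(-p)\prod_i\frac{p+\delta_i}{\Gamma(1+\delta_i)}\cdot\sum_{d\geq0}F(p-d)\,.$$
We treat the $\delta_i$ as small complex numbers and take Taylor coefficients at the end. The push-forward $\pi_*$ of a series in $p$ is the sum of the residues of its quotient by $\prod(p+\delta_i)$. Write $\widehat a=(2\pi\ii)^{\deg/2}a$ and $n=\dim W$. Since $\widetilde\sM^\circ$ preserves the pairing, we find
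\begin{align}
(2\pi)^{n/2}\big(g^*\alpha,\widetilde s^{\,\circ}(g^*a)\big)&=\int_W\alpha\,\Gamma_W\,\widehat a+\int_Z\alpha\,\Gamma_Z\,\widehat a\cdot\sum\mathrm{Res}\,F(s)\,,\label{eq:MB1}\\
(2\pi)^{n/2}\big(g^*\alpha,\widetilde s^{\,\circ}(O_kb)\big)&=\int_Z\alpha\,\Gamma_Z\,\widehat b\cdot\sum\mathrm{Res}\,F(s)\,e^{2\pi\ii ks}(1-e^{2\pi\ii s})\,.\label{eq:MB2}
\end{align}
The sums are over all poles with $\mathrm{Re}\,s<\frac12$. The pairings with $\jmath_*(p^l\pi^*\gamma)$ are given by $q\partial_q$-derivatives of the integrals over $Z$, as above. Together, these pairings determine the flat sections.

The sum in \eqref{eq:MB1} equals $\frac1{2\pi\ii}\int_{\mathrm{Re}\,s=1/2}F(s)\,ds$, which converges for $|\arg q|<(r+1)\pi/2$. Moving the contour to the right yields an asymptotic series in $q^{-1}$ without constant term. The expansion of $\widetilde s^{\,\circ}(g^*a)$ is thus a formal flat section in $q$ with no exponential factor. Its image under $\sI^\circ$ must be $s_W^\circ(a')$ for some $a'$. We pair with $\sI^\circ(g^*\alpha)$ and compare the leading term with \eqref{eq:MB1}, using Theorem \ref{thm:iritani}. The result is $a'=a$.

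By the reflection formula, the function in \eqref{eq:MB2} is
$$2\pi\ii\;x^{-s}\,\frac{\prod_i\Gamma(s+\delta_i)}{\Gamma(1+s)}\,,\qquad x=qe^{-(2k+1)\pi\ii}=\xi_k^{r-1}\,.$$
The sum of its residues is $2\pi\ii$ times the Meijer function $G^{r,0}_{1,r}(x)$. For $|\arg x|<(r-1)\pi$, Barnes' expansion \cite[Section 5.7]{Lu} gives
$$\frac{\ii\,(2\pi)^{r/2}}{\sqrt{r-1}}\;e^{-(r-1)\xi_k}\,\xi_k^{\,\rho-r/2}\,\big(1+O(\xi_k^{-1})\big)\,,$$
where the last factor is an asymptotic series in $\xi_k^{-1}$. The exponential factor shows that $\sI^\circ$ takes the expansion of $\widetilde s^{\,\circ}(O_kb)$ to $s_{k_0}^\circ(b')$ for some $b'$. The derivative $q\partial_q$ multiplies the leading term by $-\xi_k$, so
$$\big(\jmath_*\pi^*\gamma,\widetilde s^{\,\circ}(O_kb)\big)\sim-\frac{\ii\,\xi_k^{1-r/2}}{\sqrt{r-1}}\,(2\pi)^{-(n-r)/2}\,e^{-(r-1)\xi_k}\int_Z\gamma\,\xi_k^{\,\rho}\,\Gamma_Z\,\widehat b\,\big(1+O(\xi_k^{-1})\big)\,.$$
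We compare with Theorem \ref{thm:iritani}, using $\log\xi_k=\log\xi_{k_0}-2\pi\ii m$. The result is $b'=\pm e^{-m\rho}b$.
\end{proof}

Fix a small generic phase $\phi>0$, and let
$$\Theta=\bigoplus_u\sigma_u^\phi:H'\to H(\tW)\,.$$

\begin{prop}\label{prop:theta}
The isomorphisms $\Theta$ and $\Theta^{-1}$ are algebraic.
\end{prop}

\begin{proof}
We show that each $V_u^\phi$ is admissible and that each $\sigma_u^\phi$ is algebraic with an algebraic left inverse. This suffices, since the projectors onto the $V_u^\phi$ are then algebraic by Lemma \ref{lem:adm}.

For $u=0$, Proposition \ref{prop:MB} gives $\sigma_0^\phi=g^*$. For $u=(r-1)\xi_k$, it gives
\begin{equation}\label{eq:radial}
\sigma_u^{\phi'}=\pm\,O_k\circ e^{m\rho}\qquad\text{whenever }\ |\phi'-\arg\xi_k|<\tfrac\pi2\,.
\end{equation}
Given $u\neq0$, choose $k$ with $|\phi-\arg\xi_k|<\pi$, and rotate $\phi'$ from a generic value near $\arg\xi_k$ to $\phi$. The ray $u+\RR_{>0}e^{\ii\phi'}$ never meets $0$. The nonzero eigenvalues lie on a circle, so the ray meets at most one eigenvalue $u'$ at a time. When it does, it leaves the circle at $u'$, at an acute angle to the radius. By \eqref{eq:radial}, $V_{u'}^{\phi'}$ is then the image of some $O_{k'}$ and is admissible. So Lemma \ref{lem:mutation} applies at every crossing.
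\end{proof}

\subsection{The analytic decomposition}

\begin{prop}\label{prop:analytic}
The change of variables $t(y,w,\ttau)$ converges near the origin, and the coefficients of $\sI$ in $z$ are holomorphic on a common neighborhood. For $w=0$, small $\ttau$, and small $y\neq0$, the series $\sI$ is the asymptotic expansion of an isomorphism of connections $\sI_+$ in a sector $|\arg z-\phi|<\frac\pi2+\epsilon$. On flat sections, $\sI_+$ induces $\Theta^{-1}:H(\tW)\to H'$.
\end{prop}

\begin{proof}
Let $x=(y,w,t-t^\circ)$, and let
$$\sG(x,z)=(\sM'^{\,\circ})^{-1}\sM'\,,\qquad\widetilde\sN(y,w,\ttau,z)=(\widetilde\sM^\circ)^{-1}\widetilde\sM\,.$$
Both are holomorphic near the origin for $z\in\CC^*\cup\{\infty\}$, and both equal 1 at $z=\infty$. Their Taylor coefficients in the parameters are polynomials in $1/z$. The formal series $\sM'\sI\,\widetilde\sM^{-1}$ is independent of $\ttau$ by flatness. It is also independent of $y$ and $w$, because the residues $h/z$ and $A/z$ are nilpotent. Hence
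\begin{equation}\label{eq:birk}
(\sI^\circ)^{-1}\,\sG=\widetilde\sN\,\sI^{-1}\,.
\end{equation}
This is the formal Birkhoff factorization of \cite[Section 5.8]{I4}. It is unique among factorizations whose first factor is $1+O(1/z)$ and whose second factor has no negative powers of $z$. We now solve it analytically.

Let $S_+$ and $S_-$ be sectors of opening slightly more than $\pi$, bisected by $\phi$ and $\phi+\pi$. By (S1), $\sI^\circ$ lifts to isomorphisms of connections $\sI_\pm^\circ$ on $S_\pm$. The transition map $\mathsf{g}^\circ=\sI_-^\circ(\sI_+^\circ)^{-1}$ is flat and asymptotic to 1. After shrinking the sectors slightly, we have $\mathsf{g}^\circ=1+O(e^{-c/|z|})$ on $S_+\cap S_-$ for some $c>0$.

The matrix $\sG$ is block diagonal and satisfies
$$z\partial_z\sG=\frac1z\big(\mathsf{E}^\circ\,\sG-\sG\,(\mathsf{E}\star)\big)-[\mu,\sG]\,.$$
On each diagonal block, the commutator with $\mathsf{E}^\circ$ is nilpotent. In a suitable norm, the coefficient of $1/z$ is therefore an operator of norm less than $c/5$ for small $x$. The same holds for the equation satisfied by $\sG^{-1}$. By Gronwall's inequality, $\sG^{\pm1}=O(e^{c/(4|z|)})$. Hence
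$$\mathsf{g}(x,z)=\sG^{-1}\mathsf{g}^\circ\,\sG=1+O\big(e^{-c/(2|z|)}\big)\,,$$
uniformly in $x$. We apply the Malgrange-Sibuya theorem with parameters \cite[Section II.6]{Sab}. It provides isomorphisms $\sI_\pm(x,z):H(\tW)\to H'$, holomorphic for small $x$ and small $z\in S_\pm$, with $\sI_-=\mathsf{g}\,\sI_+$. They have a common invertible asymptotic expansion $\widehat\sI$, uniformly in $x$.

The expression $\sN=(\sI_\pm^\circ)^{-1}\sG\,\sI_\pm$ is independent of the sign, so it is holomorphic on a punctured disk. For $x=0$, it extends invertibly across $z=0$. For small $x$, it therefore has a Birkhoff factorization depending holomorphically on $x$. After multiplying $\sI_\pm$ on the right by the inverse of the factor which is holomorphic on the disk, we may assume that $\sN$ is holomorphic on $\CC^*\cup\{\infty\}$ and equals 1 at $\infty$. The Taylor coefficients of $\sN$ in $x$ have moderate growth at $z=0$, so they are polynomials in $1/z$. We obtain the formal identity $(\sI^\circ)^{-1}\sG=\sN\,\widehat\sI^{-1}$.

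By uniqueness in \eqref{eq:birk}, $\sN=\widetilde\sN$ and $\widehat\sI=\sI$ under the formal change of variables. Since
$$\widetilde\sN\cdot1=1+\ttau/z+O(z^{-2})\,,$$
the series $\ttau(x)$ is a coefficient of the holomorphic function $\sN$. So it converges, and so does its inverse $t(y,w,\ttau)$. The first claim follows.

We now have $\sI_+=\sG^{-1}\sI_+^\circ\,\widetilde\sN$, which is an isomorphism of connections. The map $\sI_+^\circ$ commutes with $h$, because $\sI^\circ$ does and the lift in (S1) is unique. At $w=0$, the flat section of $\widetilde\nabla$ attached to a class $a$ is $\widetilde\sN^{-1}y^{-h/z}\,\widetilde s^{\,\circ}(a)$. Its image under $\sI_+$ is $\sG^{-1}y^{-h/z}\,\sI_+^\circ\,\widetilde s^{\,\circ}(a)$. By the definition of $\Theta$, this is the flat section of $\nabla'$ attached to $\Theta^{-1}a$.
\end{proof}

Fix a small $y\neq0$. For each small $w$, we obtain a biholomorphism between open subsets of $\cU_\tW$ and $\cU_W\times\cU_Z^{r-1}$. After shrinking, the eigenvalues of the $r$ summands of $\nabla'$ lie in disjoint disks. So $\sI$ identifies the blocks of $\tW$ with the blocks of $W$ and of the $r-1$ copies of $Z$. For generic phases near $\phi$, the maps $\sigma_u$ of $\tW$ are the compositions of those of $W$ and $Z$ with $\Theta$. From Lemma \ref{lem:adm} and Propositions \ref{prop:transport} and \ref{prop:theta}, we conclude the following.

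\begin{cor}\label{cor:blowup}
Suppose $Z$ satisfies $(\Gamma)$. Then $W$ satisfies $(\Gamma)$ if and only if $\tW$ does. In that case, a map into the space $\Sol_u$ of a block of $W$ is split if and only if it is split for the corresponding block of $\tW$.
\end{cor}

\subsection{Proof of Theorem \ref{thm:gamma}}\label{ss:surfaces}
The minimal case is Lemma \ref{lem:minimal}. Next, suppose $\PP^n$ is mapped to a point of $B$. For $\tau\in H^2(\PP^n)$, the eigenvalues are simple, and the blocks have rank 1 and dimension 0. By Gamma conjecture II for $\PP^n$, proven in \cite{GGI}, each $V_u^\phi$ is spanned by the Chern character of an exceptional object and is therefore admissible. We have now covered all points and curves.

By Corollary \ref{cor:blowup}, condition $(\Gamma)$ for surfaces is invariant under birational equivalence over $B$. By the minimal model program over $B$, every surface is birational over $B$ to one of the following:
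\begin{enumerate}
\item[$\bullet$] a minimal $B$-variety,
\item[$\bullet$] $\PP^2$ mapped to a point,
\item[$\bullet$] $\Sigma\times\PP^1\to\Sigma\to B$, where the curve $\Sigma$ is a minimal $B$-variety.
\end{enumerate}
Only the last case remains. Every contracted rational curve is a fiber over $\Sigma$, and the spaces of stable maps are $\Sigma\times\Mbar_{0,l}(\PP^1,d)$. Regard $\tau$ as a point of $H(\PP^1)$ with coefficients in $H^{\mathrm{ev}}(\Sigma)$, and write $\tau=\overline\tau+\eta$, where $\eta$ has coefficients in $H^2(\Sigma)$. Then
$$s_{\Sigma\times\PP^1}(a\otimes b)=\Big(s_{\PP^1}(b)(\overline\tau)+\partial_\eta s_{\PP^1}(b)(\overline\tau)\Big)\cdot\Psi^\Sigma(a)\,.$$
The asymptotic expansions of the flat sections of $\PP^1$ may be differentiated in $\overline\tau$. So there are two blocks, both regular singular in the sense of Lemma \ref{lem:tame}, and $V_u^\phi=H(\Sigma)\otimes V_u^\phi(\PP^1)$. These subspaces are admissible. The derivative $\partial_\eta$ contributes a factor $1/z$, but only to the $H^0(\Sigma)$ component of $\Psi^\Sigma(a)$, which has order $z^{1/2}$. So the blocks have dimension 1, and $(\Gamma)$ holds.

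Finally, let $W$ and $W'$ be $B$-varieties which are birational over $B$. By the weak factorization theorem \cite[Theorem 0.1.1]{AKMW}, they are connected by blow-ups and blow-downs along nonsingular centers. Every intermediate variety has a projective morphism to $W$ or to $W'$, so it is a $B$-variety. If $\dim W\leq4$, the centers have dimension at most 2, and Corollary \ref{cor:blowup} applies at every step. \qed

\section{Fourier-Mukai transformation}

\subsection{Framings}
Let $X$ be a minimal $B$-variety of dimension $n$. Let $W$ satisfy $(\Gamma)$, and let $\cB_u$ be a block of $W$ near a tame point.

\begin{defn}
A {\em framing} of $\cB_u$ is an isomorphism at $w=0$,
$$\sF:\cB_u[z^{-1}]\to H(X)\otimes\cO((z))\,,$$
with the following properties.
\begin{enumerate}
\item[(i)] $\sF$ carries $\nabla$ to $d+d(u/z)+\big(\mu-c_1(X)/z\big)\frac{dz}z$.
\item[(ii)] $\sF$ preserves pairings and commutes with multiplication by $A$.
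\item[(iii)] The isomorphism $\nu:H(X)\to\Sol_u$ defined by $\nu(a)=e^{-u/z}\,\sF^{-1}\Psi^X(a)$ is split.
\end{enumerate}
\end{defn}

By Lemma \ref{lem:minimal}, $e^{-\tau_0/z}\sM$ is a framing of the unique block of $X$. In a basis of the form \eqref{eq:tame}, property (i) makes $\sF$ independent of $\tau$. The pairing and $A$ are independent of $\tau$ in such a basis as well. Together with Proposition \ref{prop:transport}, this shows that a framing continues to a framing along every path of tame points.

\subsection{Period maps}
Let $\Lambda=\CC[w]/(w^k)$. Let $\tau\in H^{\mathrm{ev}}(W)\otimes\Lambda$ have a tame value at $w=0$. Pull back a framed block along $w\mapsto(\tau(w),w)$. The result is a $\Lambda[[z]]$-module with a connection $\nabla_{w\partial_w}$ whose residue is $A/z$. Since $A$ is nilpotent, we can solve order by order in $w$ to extend $\sF$ uniquely to an isomorphism onto $H(X)\otimes\Lambda((z))$ which carries $\nabla_{w\partial_w}$ to $w\partial_w+A/z$. Let
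$$\sT(\tau)\subset H(X)\otimes\Lambda((z))$$
be the image of the block. We call $\sT$ the {\em period map} of the framed block.

By continuation of the framing, $\sT$ is defined and holomorphic on the connected manifold of $\Lambda$-points of the universal cover of the tame locus. Locally, the lattices $\sT(\tau)$ lie between $z^{\pm m}H(X)\otimes\Lambda[[z]]$ for some $m$. The same then holds everywhere by the identity theorem. So $\sT$ takes values in a finite dimensional Grassmannian.

For the framing of $X$ itself, the extension is $e^{-\tau_0(0)/z}\sM(\tau(w),w,z)$ by uniqueness. This proves the polynomiality claimed in Section \ref{ss:desc}. It also shows that $\sT$ is the composition of $\sT^X$ with the projection which forgets $\tau_0(0)$. The derivative of $\sT^X$ in a direction $v$ is given by $z^{-1}v\star$, which is nonzero on the unit if $v\neq0$. So $\sT^X$ is an immersion.

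\subsection{Proof of Theorem \ref{thm:any}}
Let $X=W_0,W_1,\dots,W_m=Y$ be the given chain. By Corollary \ref{cor:blowup}, every $W_i$ satisfies $(\Gamma)$. We construct a framed block of dimension $n$ on each $W_i$, starting with the block of $X$.

Suppose the framed block has been constructed on $W_i$. Consider the open sets supplied by Proposition \ref{prop:analytic} for the blow-up relating $W_i$ and $W_{i+1}$, with center $Z$. Tame points are dense, so we can choose corresponding points which are tame for $W_i$, $W_{i+1}$, and $Z$. Continue the framed block of $W_i$ to the chosen point along any path of tame points. There are two cases.
\begin{enumerate}
\item[$\bullet$] If $W_{i+1}$ is the blow-up of $W_i$, then $\sI$ identifies our block with a block of $W_{i+1}$.
\item[$\bullet$] If $W_i$ is the blow-up of $W_{i+1}$, then $\sI$ identifies our block with a block of $W_{i+1}$ or of $Z$. The blocks of $Z$ have dimension at most $n-2$ by $(\Gamma)$, so the second alternative is impossible.
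\end{enumerate}
In both cases, $\sI$ preserves the connection, the pairing, and the residue $A/z$. By Corollary \ref{cor:blowup}, the framing is carried to a framing.

We arrive at a framing $\sF$ of the unique block of $Y$. It differs from $e^{-\tau_0/z}\sM$ by a map which is independent of $\tau$. We may therefore write
$$\sF=\sU^{-1}e^{-\tau_0/z}\sM\,,\qquad\sU\in\mathrm{Hom}\big(H(X),H(Y)\big)((z))\,.$$
The transformation $\sU$ is symplectic and commutes with $A$. Define $\FM:H(X)\to H(Y)$ by $\nu=s_Y\circ\FM$. Then
\begin{equation}\label{eq:final}
\sU\circ\Psi^X=\Psi^Y\circ\FM\,.
\end{equation}
In particular, $\sU$ involves only finitely many powers of $z$. Since $\nu$ is split, the bijection $\FM$ is algebraic with algebraic inverse. So it restricts to an isomorphism $K(X)\to K(Y)$. By \eqref{eq:euler} and \eqref{eq:final}, it preserves $\chi$. Parts (i) and (iii) of Theorem \ref{thm:main} are proven.

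For part (ii), fix $k$, and let $\sT_i$ be the period map of the framed block of $W_i$. The isomorphism of Proposition \ref{prop:analytic} is defined for all small $w$ and respects $\nabla_{w\partial_w}$. Hence, on a nonempty open set, the period map of a blow-up is the composition of the period map of the blow-down with the submersion
$$\ttau(w)\mapsto\tau\big(y,w,\ttau(w)\big)\,.$$
All the $\sT_i$ therefore have the same generic rank $\varrho$.

Let $\mathcal G$ be the manifold of germs of $\varrho$-dimensional complex submanifolds of the Grassmannian. It is immersed in the Grassmannian by the map taking a germ to its base point. The locus where $\sT_i$ has rank $\varrho$ is connected, open, and dense. On that locus, the germ of the image of $\sT_i$ defines a continuous map to $\mathcal G$. The images of consecutive maps meet, so all of them lie in one connected component of $\mathcal G$. For $i=0$, we obtain the germs of $\sT^X$. For $i=m$, we obtain the germs of $\sU^{-1}\sT^Y$, since $\sU$ commutes with $A$. Applying $\sU$ to this component gives the required analytic continuation. \qed

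\subsection{Proof of Theorem \ref{thm:main}}
As in Section \ref{ss:surfaces}, weak factorization connects $X$ and $Y$ by blow-ups and blow-downs of $B$-varieties whose centers have dimension at most 2. The centers satisfy $(\Gamma)$ by Theorem \ref{thm:gamma}, so Theorem \ref{thm:any} applies. \qed

\end{document}
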